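\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\Q{{\mathbf{Q}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\ZN{{\mathbf{Z}_N}}
\newcommand\Fp{{\mathbf{F}_p}}
\newcommand\E{{\mathbf{E}}}
\newcommand\cB{{\mathcal{B}}}
\newcommand\cC{{\mathcal{C}}}
\newcommand\cF{{\mathcal{F}}}
\newcommand\cG{{\mathcal{G}}}
\newcommand\cH{{\mathcal{H}}}
\newcommand\cP{{\mathcal{P}}}
\newcommand\cut{\operatorname{cut}}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}
  \newtheorem{conjecture}{Conjecture}
  \newtheorem{proposition}{Proposition}
  \newtheorem{lemma}{Lemma}
  \newtheorem{claim}{Claim}
  \newtheorem{corollary}{Corollary}
\theoremstyle{remark}
  \newtheorem{remark}{Remark}
\theoremstyle{definition}
  \newtheorem{definition}{Definition}

\begin{document}

\title[Constellations in sparse products and prime values]{Constellations in sparse products and in prime values of polynomials}
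\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a multidimensional Szemer\'edi theorem relative to Cartesian powers of a pseudorandom measure, under a linear forms condition whose complexity does not depend on the density. This confirms a suggestion of Fox and Zhao. The method also shows that any subset of $[1,N]^d$ of size $\gg N^d/\log^m N$ on which $m$ given irreducible, pairwise non-proportional polynomials are all prime contains constellations of every shape.
\end{abstract}

\maketitle

\section{Introduction}

Let $S\subset\Z^d$ be finite. A \emph{constellation of shape $S$} is a set $x+rS$ with $x\in\Z^d$ and $r$ a non-zero integer. Furstenberg and Katznelson \cite{fk} found constellations of every shape in every dense subset of $\Z^d$, and Green and Tao \cite{gt} found them in every relatively dense subset of the primes. The following common extension was conjectured by Tao \cite{tao-g} and proved in \cite{cmt} and \cite{tz}. A short proof is given in \cite{fz}.

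\begin{theorem}[Cook-Magyar-Titichetrakun, Tao-Ziegler]\label{known}
A set of $d$-tuples of primes with positive relative upper density contains constellations of every shape.
\end{theorem}

There are several relatives of this result. Tao \cite{tao-g} treated the Gaussian primes, and Kai, Mimura, Munemasa, Seki and Yoshino \cite{kmmsy} the prime elements of any number field. Shapes in general position, in which no two points share a coordinate, had been found in dense sets of prime tuples by Cook and Magyar \cite{cm}. Lott, Magyar, Petridis and Pintz \cite{lmpp} extended this to polynomial configurations satisfying a similar restriction.

These variants rest on a relative Szemer\'edi theorem. The ambient set is majorized by a measure $\nu$, and $\nu$ has to satisfy finitely many correlation estimates, which are determined by the shape alone (see \cite{gt}, \cite{cfz}). Theorem \ref{known} is different. A product $\nu(x_1)\nu(x_2)$ is not pseudorandom, because three vertices of an axis-parallel rectangle in a product set force the fourth. All three proofs therefore use a linear forms condition whose complexity tends to infinity as the relative density tends to $0$. This is a real limitation. Sieve methods give more correlation estimates only at the cost of a smaller relative density. The proofs in \cite{tz} and \cite{fz} instead use the asymptotics for linear equations in primes \cite{gt-linear}, \cite{gtz}, which have no known counterpart for most sparse sets. Fox and Zhao \cite[Remarks after Theorem 2]{fz} suggested that the limitation can be removed.

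\begin{conjecture}\label{conj}
The multidimensional Szemer\'edi theorem holds relative to $\nu(x_1)\cdots\nu(x_d)$ under a linear forms condition on $\nu$ whose complexity depends only on the shape.
\end{conjecture}

Our first result proves this. Let $N$ be an odd prime. We say that $\nu:\ZN\to[0,\infty)$ satisfies the \emph{$(L,\eta)$-linear forms condition} if
\[
\Big|\E_{y\in\ZN^L}\,\nu(\ell_1(y))\cdots\nu(\ell_t(y))-1\Big|\le\eta
\]
whenever $t\le L$ and $\ell_1,\dots,\ell_t$ are non-zero, pairwise non-proportional linear forms with integer coefficients in $[-L,L]$.

\begin{theorem}[Szemer\'edi for sparse products]\label{product}
For every finite $S\subset\Z^d$ there is an integer $L=L(S)$ with the following property. For every $\delta>0$ there is $\eta>0$ such that, if $\nu$ satisfies the $(L,\eta)$-linear forms condition and $A\subset\ZN^d$ satisfies $\E_x1_A(x)\nu(x_1)\cdots\nu(x_d)\ge\delta$, then
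\[
\E_{x\in\ZN^d,\,r\in\ZN}\prod_{v\in S}1_A(x+rv)\prod_{a=1}^d\prod_{c\in S_a}\nu(x_a+cr)\ge\eta .
\]
Here $S_a$ is the set of $a$-th coordinates of the points of $S$.
\end{theorem}

Since $L$ is independent of $\delta$, the theorem applies to polynomially sparse sets.

\begin{corollary}\label{random}
For every finite $S\subset\Z^d$ there is $c=c(S)>0$ with the following property. Let $P$ contain each element of $\ZN$ independently with probability $p\ge N^{-c}$, and fix $\delta>0$. With probability tending to $1$ as $N\to\infty$, every $A\subset P^d$ with $|A|\ge\delta|P|^d$ contains a set $x+rS$ with $r\ne0$.
\end{corollary}

The same independence allows us to apply the method to sieve majorants, and so to replace the coordinate functions in Theorem \ref{known} by arbitrary polynomials.

\begin{theorem}[Constellations in prime values]\label{primes}
Let $F_1,\dots,F_m\in\Z[x_1,\dots,x_d]$ be non-constant, irreducible over $\Q$ and pairwise non-proportional. Let $S\subset\Z^d$ be finite, and let $\kappa$ be the number of distinct polynomials in $(x,r)$ among the $F_a(x+rv)$ with $1\le a\le m$ and $v\in S$. There is $L$, depending only on the $F_a$ and on $S$, such that for every $\delta>0$ there are $c>0$ and $N_0$ with the following property.

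Let $Q\subset\Z^d$ be any cube of side $N\ge N_0$. Let $A\subset Q$ satisfy $|A|\ge\delta N^d/\log^mN$, and suppose that $|F_1(x)|,\dots,|F_m(x)|$ are prime for every $x\in A$. Then for $\log^LN\le H\le N$,
\[
\#\{(x,r): x+rS\subset A,\ 0<|r|\le H\}\ge c\,\frac{N^dH}{\log^\kappa N}.
\]
\end{theorem}

The orders of magnitude in the hypothesis and in the conclusion are those predicted by the Bateman-Horn conjecture. To make $r$ positive, apply the theorem to $S\cup(-S)$. Taking $F_a=x_a$ gives Theorem \ref{known}, and taking a norm form gives constellations of prime elements in a number field, in both cases with polylogarithmic $r$. (For the primes in dimension one such bounds are due to Tao and Ziegler \cite{tz-narrow}; see Shao \cite{shao} for good values of $L$.) In these known cases the polynomials split into linear factors over $\overline{\Q}$. Here are some cases in which they do not, or in which linear and non-linear conditions are mixed.

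\begin{corollary}\label{examples}
Each of the following sets contains infinitely many constellations of every shape:
\begin{enumerate}
\item the quaternions in $\Z^4$ of prime norm;
\item the integer matrices of a given size whose determinant is prime;
\item the pairs $(x,y)\in\Z^2$ such that $x^2+y^4$ is prime;
\item the pairs $(x,y)\in\Z^2$ such that $x^3+2y^3$ is prime;
\item the pairs of primes $(p,q)$ such that $p^2+4q^2$ is prime.
\end{enumerate}
\end{corollary}

The main new ingredient is an inverse theorem for box norms on hypergraphs with sparse weights on faces of all dimensions (Proposition \ref{inverse}). We do not use the inverse theorem for the Gowers norms, and we prove the removal lemma that we need.

\section{Outline of the proof and notation}

\subsection{Notation}
We fix polynomials $F_1,\dots,F_m$ as in Theorem \ref{primes} and a shape $S=\{v_1,\dots,v_k\}$. Let $\cG_a$ be the set of distinct polynomials $F_a(x+rv_j)$ in the variables $(x,r)$, and let $\kappa_a=|\cG_a|$. Setting $r=0$ shows that the sets $\cG_a$ are disjoint, so $\kappa=\sum_a\kappa_a$.

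For a prime $p$, let $\gamma_a(p)$ be the proportion of $x\in\Fp^d$ with $F_a(x)=0$. Thus $\gamma_a(p)\ll1/p$. Given sets $\cP_1,\dots,\cP_m$ of primes not exceeding $N$, we call $x\in\Z^d$ \emph{sifted} if $p\nmid F_a(x)$ for all $a$ and all $p\in\cP_a$. We put
\[
\Pi_a=\exp\Big(-\sum_{p\in\cP_a}\gamma_a(p)\Big),\qquad\text{so that}\qquad \Pi_a\gg(\log N)^{-C}.
\]

The symbol $\E$ denotes an average over a finite set, and $\E(f|\cB)$ a conditional expectation. A function is \emph{$1$-bounded} if it takes values in $[-1,1]$. Implied constants and constants called $C$ may depend on the $F_a$ and on $S$. In statements about weight systems they depend only on the number $n$ of vertex classes. Any other dependence is shown by a subscript.

\subsection{Outline of the proof}
The dense multidimensional Szemer\'edi theorem follows from the hypergraph removal lemma of Gowers \cite{gowers} and Nagle, R\"odl, Schacht and Skokan \cite{nrs}, \cite{rs}. As in \cite{cmt}, we need a version with weights on faces of every dimension.

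A weight system, defined in Section \ref{S4}, consists of finite sets $V_j$ ($j\in J$) together with weights that give an integral $\int_e$ on $V_e=\prod_{j\in e}V_j$ for each $e\subset J$. It is $\eta$-pseudorandom if the weighted density of each complete partite configuration with at most $2|J|$ vertices is within $\eta$ of $1$.

\begin{theorem}[Weighted removal lemma]\label{removal}
For every $n$ and $\epsilon>0$ there is $\eta>0$ with the following property. Take an $\eta$-pseudorandom weight system with $|J|=n$, a non-empty family $\cH$ of proper subsets of $J$, and sets $A_e\subset V_e$ for $e\in\cH$. Put $X=\{x\in V_J:x_e\in A_e\text{ for all }e\in\cH\}$, and suppose that $\int_J1_X\le\eta$. Then there are sets $D_e\subset V_e$ with $\int_e1_{D_e}\le\epsilon$ such that every $x\in X$ has $x_e\in D_e$ for some $e\in\cH$.
\end{theorem}

In the removal lemma of \cite{cmt}, the order of pseudorandomness depends on $\epsilon$ and the conclusion refers to perturbed weights. Those of \cite{tao-g} and \cite{cfz} allow weights only on the faces of top dimension.

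From Theorem \ref{removal} we derive a relative Szemer\'edi theorem. Its hypothesis, the polynomial forms condition of Section \ref{S4}, is a finite list of estimates. The list depends only on the $F_a$ and on $S$.

\begin{theorem}[Relative Szemer\'edi]\label{relative}
For every $\delta>0$ there is $\eta=\eta(k,\delta)>0$ with the following property. Let $V=\{Wi:|i|\le M\}$, where $W,M$ are positive integers, and let $U\subset\Z^d$ be finite and non-empty. Suppose that $\nu_1,\dots,\nu_m:\Z\to[0,\infty)$ satisfy the $\eta$-polynomial forms condition on $(U,V)$. If $A\subset\Z^d$ satisfies
\[
A+Vv_1+\dots+Vv_k\subset U\qquad\text{and}\qquad\sum_{x\in A}\prod_{a=1}^m\nu_a(F_a(x))\ge\delta|U|,
\]
then
\[
\sum_{\substack{x+rS\subset A\\ |r|\le kWM}}\ \prod_{a=1}^m\prod_{G\in\cG_a}\nu_a(G(x,r))\ge\eta|U||V| .
\]
\end{theorem}

Theorem \ref{product} is essentially the case $F_a=x_a$. For Theorem \ref{primes} we also need majorants, which we build from the divisor sums of Goldston and Y{\i}ld{\i}r{\i}m \cite{gy}.

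\begin{theorem}[Goldston-Y{\i}ld{\i}r{\i}m for sifted sets]\label{majorant}
There is $L$, depending only on the $F_a$ and on $S$, such that for every $\eta>0$ there are $W$ and $N_0$ with the following property. Let $Q$ be a cube of side $N\ge N_0$, let $\cP_1,\dots,\cP_m$ be sets of primes not exceeding $N$, and let $A\subset Q$ be a set of $\delta N^d\prod_a\Pi_a$ sifted points. Let $\log^LN\le H\le N$, and put $M=\lfloor H/kW\rfloor$ and $V=\{Wi:|i|\le M\}$. Then there are a finite set $U\subset\Z^d$, a subset $A'\subset A$, functions $\nu_a:\Z\to[0,\infty)$ and numbers $Z_a\gg\Pi_a$ such that:
\begin{enumerate}
\item $A'+Vv_1+\dots+Vv_k\subset U$ and $|U|\gg(N/W)^d$;
\item $\nu_a(F_a(x))=1/Z_a$ for all $x\in A'$;
\item $|A'|\gg\delta|U|\prod_aZ_a$;
\item $\nu_1,\dots,\nu_m$ satisfy the $\eta$-polynomial forms condition on $(U,V)$.
\end{enumerate}
\end{theorem}

It is essential that the implied constant in (3) does not depend on $\eta$. The last two theorems combine to give a statement about arbitrary sifted sets.

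\begin{theorem}[Constellations in sifted sets]\label{sifted}
There is $L$, depending only on the $F_a$ and on $S$, such that for every $\delta>0$ and all sufficiently large $N$ the following holds, uniformly in the sets $\cP_a$. If $A$ is a set of at least $\delta N^d\prod_a\Pi_a$ sifted points in a cube of side $N$, and $\log^LN\le H\le N$, then
\[
\#\{(x,r):x+rS\subset A,\ 0<|r|\le H\}\gg_\delta N^dH\prod_a\Pi_a^{\kappa_a}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{sifted} using Theorems \ref{relative} and \ref{majorant}]
Let $c_1$ be the implied constant in (3), and apply Theorem \ref{majorant} with $\eta=\eta(k,c_1\delta)$. Then $A'$ satisfies the hypotheses of Theorem \ref{relative} with $c_1\delta$ in place of $\delta$. By (2), each pair with $x+rS\subset A'$ has weight $\prod_aZ_a^{-\kappa_a}$. The number of such pairs with $|r|\le H$ is therefore at least
\[
\eta|U||V|\prod_aZ_a^{\kappa_a}\gg_\delta N^dH\prod_a\Pi_a^{\kappa_a}.
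\]
At most $N^d$ of them have $r=0$. Since $\Pi_a\gg(\log N)^{-C}$, these are negligible if we take $L>C\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primes} using Theorem \ref{sifted}]
Let each $\cP_a$ be the set of primes up to $N^{1/2}$. Then $\Pi_a\asymp1/\log N$, by Lemma \ref{mertens} below. A non-constant polynomial takes any one value at $O(N^{d-1})$ points of $Q$, so only $O(N^{d-1/2})$ points of $Q$ have $|F_a(x)|\le N^{1/2}$ for some $a$. All other points of $A$ are sifted, and Theorem \ref{sifted} applies to them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
We need arbitrarily large cubes, of side $N$ say, that contain $\gg N^d/\log^mN$ points of the set. Here $m=3$ in case (5) and $m=1$ otherwise. In case (1) this follows from Jacobi's formula, by which an odd prime $p$ is a sum of four squares in $8(p+1)$ ways. In cases (2), (4) and (5) it follows from the asymptotic formulas of Kotsovolis and Woo \cite{kw}, Heath-Brown \cite{hb}, and Green and Sawhney \cite{gs} respectively. In case (3), Friedlander and Iwaniec \cite{fi} give $\gg N^3/\log N$ points in $[1,N^2]\times[1,N]$, and we cut this rectangle into $N$ squares.
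\end{proof}

\begin{remark}
By Chen's theorem \cite{chen}, there are $\gg N/\log^2N$ primes $p\le N$ such that $p+2$ has at most two prime factors, none smaller than $N^{1/10}$. Theorem \ref{sifted}, applied to the $2d$ polynomials $x_a$ and $x_a+2$, shows that dense subsets of the $d$-th Cartesian power of this set contain constellations of every shape.
\end{remark}

\begin{remark}
Weights on lower faces arise exactly when some $F_a$ is invariant in a direction $v_i-v_j$. This happens for Cartesian powers and in case (5) of Corollary \ref{examples}, and it is there that the full strength of Theorem \ref{removal} is used. In cases (1)--(4) all weights lie on top faces, as in \cite{tao-g}.
\end{remark}

Section \ref{S3} contains a removal lemma for $\sigma$-algebras with a certain independence property. We define pseudorandom weight systems in Section \ref{S4}, and prove a finite form of that property for them in Sections \ref{S5} and \ref{S6}. Theorems \ref{removal}, \ref{relative} and \ref{product} follow in Section \ref{S7}. Sections \ref{S8}--\ref{S10} contain the arithmetic, and prove Theorem \ref{majorant}.

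\section{The removal lemma in probability spaces}\label{S3}

The result of this section is a form of the infinitary removal lemmas of Tao \cite{tao-inf} and Austin \cite{austin}, and its proof follows theirs. We give the details because we need a second measure that is only dominated by the first on each face.

Let $(\Omega,\cB,\mu)$ be a probability space, and let $J$ be a set of size $n$. Let $\cB_e\subset\cB$ ($e\subset J$) be $\sigma$-algebras that increase with $e$, with $\cB_\emptyset=\{\emptyset,\Omega\}$. Write $\cB_{e,s}$ for the $\sigma$-algebra generated by all $\cB_\sigma$ with $\sigma\subset e$ and $|\sigma|\le s$. All conditional expectations refer to $\mu$.

\begin{definition}
The family $(\cB_e)$ is \emph{regular} if the following holds whenever $\emptyset\ne e\subsetneq J$. If $f\in L^\infty(\cB_e)$ satisfies $\E(f|\cB_{e,|e|-1})=0$, and $g_t\in L^\infty(\cB_{J\setminus t})$ for $t\in e$, then $\int f\prod_{t\in e}g_t\,d\mu=0$.
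\end{definition}

\begin{proposition}[Infinitary removal]\label{infinitary}
Let $(\cB_e)$ be regular, and let $\cH$ be a non-empty family of proper subsets of $J$. Let $\lambda$ be a finite measure on $\cB$ such that $\lambda\le\mu$ on $\cB_e$ for every $e\in\cH$. If $E_e\in\cB_e$ for $e\in\cH$ and $\mu(\bigcap_eE_e)=0$, then $\lambda(\bigcap_eE_e)=0$.
\end{proposition}

\begin{proof}
We prove the statement for sets $E_e\in\cB_{e,s}$ by induction on $s$. The case $s=n-1$ is the proposition. If $s=0$, one of the $E_e$ is empty and there is nothing to prove.

Let $1\le s\le n-1$, and let $\sigma$ denote subsets of $J$ of size $s$. For $f_\sigma\in L^\infty(\cB_\sigma)$ and $h\in L^\infty(\cB_{J,s-1})$ we have
\begin{equation}\label{factor}
\int h\prod_\sigma f_\sigma\,d\mu=\int h\prod_\sigma\E(f_\sigma|\cB_{\sigma,s-1})\,d\mu .
\end{equation}
To see this, we may assume by linearity and approximation that $h$ is a product of $\cB_\tau$-measurable functions with $|\tau|<s$. We then replace the $f_\sigma$ one at a time. Regularity permits this, since every other factor is $\cB_{J\setminus t}$-measurable for some $t\in\sigma$.

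Choose finite algebras $\cF_{\sigma,1}\subset\cF_{\sigma,2}\subset\dots\subset\cB_\sigma$, and for each $e\subset J$ put
\[
\cC_{e,l}=\cB_{e,s-1}\vee\bigvee_{\sigma\subset e}\cF_{\sigma,l}.
\]
Each $E_e$ is measurable with respect to countably many generators of $\cB_{e,s}$. We can therefore make the choice so that $E_e\in\bigvee_l\cC_{e,l}$ for all $e\in\cH$.

\begin{claim}
If $f\in L^\infty(\cB_{e,s})$, then $\E(f|\cC_{J,l})=\E(f|\cC_{e,l})$.
\end{claim}

It is enough to treat $f=g\prod_{\sigma\subset e}f_\sigma$ with $g\in L^\infty(\cB_{e,s-1})$ and $f_\sigma\in L^\infty(\cB_\sigma)$. Put $\bar f_\sigma=\E(f_\sigma|\cC_{\sigma,l})$. For $a_\sigma\in\cF_{\sigma,l}$, the functions $f_\sigma1_{a_\sigma}$ and $\bar f_\sigma1_{a_\sigma}$ have the same conditional expectation on $\cB_{\sigma,s-1}$. By \eqref{factor}, $f$ and $g\prod_{\sigma\subset e}\bar f_\sigma$ have the same integral against every function $h\prod_{\sigma\subset J}1_{a_\sigma}$ with $h\in L^\infty(\cB_{J,s-1})$. Hence $\E(f|\cC_{J,l})=g\prod_{\sigma\subset e}\bar f_\sigma$. This is $\cC_{e,l}$-measurable, which proves the claim.

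Now define
\[
E_{e,l}=\big\{\E(1_{E_e}|\cC_{e,l})>1-1/|\cH|\big\}\in\cC_{e,l},\qquad X_l=\bigcap_{e\in\cH}E_{e,l}.
\]
By the claim and the union bound, the conditional probability of $\bigcap_eE_e$ given $\cC_{J,l}$ is positive almost everywhere on $X_l$. Hence $\mu(X_l)=0$. By martingale convergence,
\[
\lambda(E_e\setminus E_{e,l})\le\mu(E_e\setminus E_{e,l})\to0\qquad(l\to\infty).
\]
So it suffices to prove that $\lambda(X_l)=0$ for each $l$.

The set $X_l$ is a finite union of sets $Y=\bigcap_\sigma a_\sigma\cap\bigcap_{e\in\cH}E'_e$. Here $\sigma$ runs over the $s$-sets contained in some member of $\cH$, each $a_\sigma$ is an atom of $\cF_{\sigma,l}$, and $E'_e\in\cB_{e,s-1}$. Let $\tilde a_\sigma=\{\E(1_{a_\sigma}|\cB_{\sigma,s-1})>0\}$. Since $\mu(Y)=0$, identity \eqref{factor} shows that $\bigcap_\sigma\tilde a_\sigma\cap\bigcap_eE'_e$ is $\mu$-null. Each $\tilde a_\sigma$ lies in $\cB_{e,s-1}$ for some $e\in\cH$, so this set is $\lambda$-null by the induction hypothesis. Finally, $a_\sigma\setminus\tilde a_\sigma$ is a $\mu$-null set in $\cB_\sigma$, and is therefore $\lambda$-null. Thus $\lambda(Y)=0$.
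\end{proof}

\section{Pseudorandom weight systems}\label{S4}

Our setting is that of \cite{cmt}. A \emph{weight system} on a set $J$ of size $n$ consists of non-empty finite sets $V_j$ ($j\in J$) and functions $\rho_\sigma:V_\sigma\to[0,\infty)$ for $\emptyset\ne\sigma\subset J$.

A \emph{blow-up} is a finite set $I$ with a map $\pi:I\to J$, which need not be onto. Elements of $I$ with the same image are \emph{twins}. The set $J$ is a blow-up, and so is any subset of a blow-up. We put $V_I=\prod_{i\in I}V_{\pi(i)}$ and
\[
\mu_I(x)=\prod_{\substack{\emptyset\ne\sigma\subset I\\ \pi\text{ injective on }\sigma}}\rho_{\pi(\sigma)}(x_\sigma),\qquad\int_If=\E_{x\in V_I}f(x)\mu_I(x).
\]
No factor of $\mu_I$ involves two twins. If $e\subset I$, we regard functions on $V_e$ as functions on $V_I$. If $T\subset I$, we write $I[T]$ for the blow-up obtained by adding a new twin $t'$ of each $t\in T$.

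\begin{definition}[Pseudorandom weight systems]
Let $0<\eta\le1$. The system is \emph{$\eta$-pseudorandom} if $|\int_I1-1|\le\eta$ for every blow-up with $|I|\le2n$.
\end{definition}

In such a system we can integrate out variables and still have bounded functions. This is the observation behind the densification method of \cite{cfz}.

\begin{lemma}\label{project}
Let the system be $\eta$-pseudorandom, and let $e\subset I$ with $|I|\le2n-1$. For every $1$-bounded $f$ on $V_I$ there is a $1$-bounded $P_ef$ on $V_e$ such that, for all $1$-bounded $g$ on $V_e$,
\[
\int_Ifg=\int_e(P_ef)g+O(\eta^{1/2}).
\]
Moreover $\int_Ig=\int_eg+O(\eta^{1/2})$ for all such $g$.
\end{lemma}

\begin{proof}
By iteration we may assume that $e=I\setminus t$. Write $\mu_I=\mu_e\theta_t$, where $\theta_t$ is the product of the factors with $t\in\sigma$. Put $M_tf=\E_{x_t}f\theta_t$, so that $\int_Ifg=\int_e(M_tf)g$. Since $\mu_{I[t]}=\mu_e\theta_t\theta_{t'}$, we have
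\[
\int_e(M_t1-1)^2=\int_{I[t]}1-2\int_I1+\int_e1\le4\eta .
\]
Hence $\int_e|M_t1-1|\ll\eta^{1/2}$, which gives the second assertion. For the first, let $P_ef$ be the truncation of $M_tf$ to $[-1,1]$. As $|M_tf|\le M_t1$, we have $|M_tf-P_ef|\le|M_t1-1|$.
\end{proof}

We now describe the weight system attached to the $F_a$ and $S$. Let $J=\{0,1,\dots,k\}$, and take variables $y_0\in\Z^d$ and $y_1,\dots,y_k\in\Z$. Put
\begin{equation}\label{param}
x=y_0-\sum_{i=1}^ky_iv_i,\qquad r=\sum_{i=1}^ky_i,\qquad\psi_j(y)=x+rv_j=y_0+\sum_{i=1}^ky_i(v_j-v_i).
\end{equation}
Note that $\psi_j$ does not depend on $y_j$. The map $y\mapsto(x,r)$ is onto, so we may identify $\cG_a$ with the set of distinct polynomials $F_a\circ\psi_j$. Let $\cG=\bigcup_a\cG_a$. The \emph{type} $a(G)$ of $G\in\cG_a$ is $a$, and its \emph{support} is the set of $j\in J$ such that $G$ depends on $y_j$. Every support contains $0$.

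For a blow-up $I$, take a copy $y_i$ of the variable $y_{\pi(i)}$ for each $i\in I$. A \emph{lift} of $G\in\cG$ is obtained by replacing $y_j$, for each $j$ in the support of $G$, by one of its copies. A lift has the same type as $G$. Let $\cG_I$ be the list of all lifts of all members of $\cG$.

\begin{lemma}\label{forms}
\textup{(i)} The members of $\cG_I$ are irreducible over $\Q$ and pairwise non-proportional.

\textup{(ii)} For $1\le j\le k$, the members of $\cG$ that do not depend on $y_j$ are exactly $F_1\circ\psi_j,\dots,F_m\circ\psi_j$.
\end{lemma}

\begin{proof}
(i) An invertible linear change of variables turns $F_a\circ\psi_j$ into $F_a(y_0)$, so it is irreducible, and so are its lifts. Two proportional lifts involve the same copies of the variables, so they come from members of $\cG$ that are proportional. If $F_a\circ\psi_i=cF_b\circ\psi_j$, then setting $y_1=\dots=y_k=0$ gives $a=b$ and $c=1$. The two lifts are therefore the same entry of the list.

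(ii) Suppose that $F_a\circ\psi_i$ does not depend on $y_j$. It agrees with $F_a\circ\psi_j$ when $r=0$, and we can make $r=0$ by changing $y_j$ alone. Hence the two polynomials are equal.
\end{proof}

Given functions $\nu_a:\Z\to[0,\infty)$ and finite sets $U\subset\Z^d$ and $V\subset\Z$, put $V_0=U$ and $V_1=\dots=V_k=V$. Let $\rho_\sigma$ be the product of $\nu_{a(G)}(G(y))$ over all $G\in\cG$ with support $\sigma$. Then
\begin{equation}\label{muI}
\mu_I(y)=\prod_{G\in\cG_I}\nu_{a(G)}(G(y)).
\end{equation}

\begin{definition}[Polynomial forms condition]
The functions $\nu_1,\dots,\nu_m$ satisfy the \emph{$\eta$-polynomial forms condition on $(U,V)$} if this weight system is $\eta$-pseudorandom. That is, the average of \eqref{muI} over $V_I$ is within $\eta$ of $1$ whenever $|I|\le2k+2$.
\end{definition}

\section{Box norms}\label{S5}

In this section and the next we fix an $\eta$-pseudorandom weight system with $|J|=n$. Let $I$ be a blow-up and $f$ a real function on $V_I$. For $t\in I$, let $\Delta_tf$ be the function on $V_{I[t]}$ obtained by multiplying $f$ by the copy of $f$ in which $x_{t'}$ replaces $x_t$.

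\begin{definition}
Let $\emptyset\ne T=\{t_1,\dots,t_q\}\subset I$. We put
\[
\Box_{I,T}(f)=\int_{I[T]}\Delta_{t_1}\cdots\Delta_{t_q}f .
\]
A \emph{$T$-cut function} on $V_I$ is a product $\prod_{t\in T}b_t$, where each $b_t$ is $1$-bounded and does not depend on $x_t$. We write $\cut_{I,T}(f)$ for the maximum of $\int_Ifb$ over all $T$-cut functions $b$.
\end{definition}

Thus $\Box_{I,T}(f)$ is the $2^q$-th power of the weighted box norm of $f$ in the variables of $T$, with the other variables as parameters. The next inequality is standard; compare \cite[Appendix B]{gt-linear} and \cite{cmt}.

\begin{proposition}[Generalized von Neumann]\label{gvn}
Let $\emptyset\ne T\subset e\subset I$ with $|I|+|T|\le2n-1$, and let $f$ be a $1$-bounded function on $V_e$. Then
\[
\cut_{I,T}(f)^{2^{|T|}}\le\Box_{e,T}(f)+O(\eta^{1/2}).
\]
\end{proposition}

\begin{proof}
Let $b$ be a $T$-cut function on $V_I$. Pick $t\in T$ and write $b=b_tb'$. With $M_t$ as in the proof of Lemma \ref{project}, the Cauchy-Schwarz inequality gives
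\[
\Big(\int_Ifb\Big)^2=\Big(\int_{I\setminus t}b_tM_t(fb')\Big)^2\le(1+\eta)\int_{I[t]}\Delta_tf\cdot\Delta_tb' .
\]
The function $\Delta_tb'$ is a $(T\setminus t)$-cut function on $V_{I[t]}$, or is $1$ if $T=\{t\}$. Repeating this step for each element of $T$, we get $(\int_Ifb)^{2^{|T|}}\le\Box_{I,T}(f)+O(\eta)$. Lemma \ref{project}, applied to $e[T]\subset I[T]$, shows that $\Box_{I,T}(f)=\Box_{e,T}(f)+O(\eta^{1/2})$.
\end{proof}

\section{An inverse theorem}\label{S6}

Without weights, the converse of Proposition \ref{gvn} is proved by fixing the primed variables. With weights this fails, because the factors that join primed to unprimed variables remain, and they are unbounded. In \cite{cmt} these factors are absorbed into the weight system. Each use of the converse then requires more pseudorandomness, and this is the source of the dependence on the density.

Fixing the primed variables does work when all the elements of $T$ are twins, since no weight joins two of them. We reduce to this case by exchanging the elements of $T$, one at a time, for twins of a single element.

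\begin{proposition}[Inverse theorem for weighted box norms]\label{inverse}
For every $\alpha>0$ there is $\beta=\beta(\alpha,n)>0$ with the following property. Suppose that $\eta\le\beta$. Let $e$ be a blow-up, and let $\emptyset\ne T\subset e$ with $|e|+|T|\le2n-2$. If $f$ is $1$-bounded on $V_e$ and $\Box_{e,T}(f)\ge\alpha$, then $\cut_{e,T}(f)\ge\beta$.
\end{proposition}

\begin{proof}
Write $Y\gtrsim1$ if $Y$ is at least a positive constant depending only on $\alpha$ and $n$, provided that $\eta$ is small enough in terms of $\alpha$ and $n$. Define the \emph{defect} of $T$ to be $|T|$ minus the size of the largest class of twins in $T$. We use induction on $|T|$ and, for given $|T|$, on the defect. The blow-up $e$ varies during the induction.

\emph{Defect zero.} This includes the case $|T|=1$. Put $q=|T|$ and $z=x_{e\setminus T}$. There is a function $\theta\ge0$ such that
\[
\mu_e=\mu_{e\setminus T}(z)\prod_{t\in T}\theta(z,x_t),\qquad\mu_{e[T]}=\mu_{e\setminus T}(z)\prod_{t\in T}\theta(z,x_t)\theta(z,x_{t'}).
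\]
Let $K(z)=(\E_x\theta(z,x))^q$. The integrals $\int_{e\setminus T}$ of $1$, $K$ and $K^2$ are all within $\eta$ of $1$, so $\int_{e\setminus T}(K-1)^2\le4\eta$. Since $|K^2-K|\le(K-1)^2+|K-1|$, it follows that $\int_{e\setminus T}|K^2-K|\ll\eta^{1/2}$.

For $z$ with $K(z)>0$, choose all the $x_t$ and $x_{t'}$ independently, with law proportional to $\theta(z,\cdot)$. Let $B(z)$ be the expectation of $\Delta_{t_1}\cdots\Delta_{t_q}f$, so that $|B(z)|\le1$. We can fix the $x_{t'}$, depending on $z$, so that the expectation over the $x_t$ is at least $B(z)$. Each of the $2^q$ factors other than $f$ itself omits some $x_t$. Their product is therefore a $T$-cut function $b$ on $V_e$. (Where $K(z)=0$, put $B(z)=0$ and fix the $x_{t'}$ arbitrarily.) Then
\[
\int_efb\ge\int_{e\setminus T}KB=\int_{e\setminus T}K^2B+O(\eta^{1/2})=\Box_{e,T}(f)+O(\eta^{1/2})\gtrsim1 .
\]

\emph{Positive defect.} Choose $s$ in a largest class of twins in $T$, and choose $u\in T$ outside this class. Put
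\[
e^+=e[s],\qquad T_0=T\setminus\{s,u\},\qquad e^*=e^+\setminus u,\qquad T^*=T_0\cup\{s,s'\}.
\]
Write $\Delta_sf=ff'$. The function $f$ does not depend on $x_{s'}$, and $f'$ does not depend on $x_s$.

\emph{Step 1.} We have $\Box_{e^+,T\setminus s}(ff')=\Box_{e,T}(f)\ge\alpha$ and $|e^+|+|T\setminus s|=|e|+|T|$. By the induction on $|T|$, there are $1$-bounded functions $a_t$ on $V_{e^+\setminus t}$, for $t\in T\setminus s$, such that
\begin{equation}\label{step1}
\int_{e^+}\Phi\,a_u\gtrsim1,\qquad\text{where}\quad\Phi=ff'\prod_{t\in T_0}a_t .
\end{equation}
Observe that $\Phi$ is a $T^*$-cut function on $V_{e^+}$, and that $a_u$ is a function on $V_{e^*}$.

\emph{Step 2.} We replace $a_u$ by a $T^*$-cut function on $V_{e^*}$. Let $D=P_{e^*}\Phi$. By \eqref{step1} and Lemma \ref{project} we have $\int_{e^*}Da_u\gtrsim1$, so $\int_{e^*}D^2\gtrsim1$ by Cauchy-Schwarz. Lemma \ref{project} then gives $\int_{e^+}\Phi D\gtrsim1$, and therefore $\cut_{e^+,T^*}(D)\gtrsim1$. Since $|e^+|+|T^*|=|e|+|T|+1\le2n-1$, Proposition \ref{gvn} shows that $\Box_{e^*,T^*}(D)\gtrsim1$.

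Now $|e^*|=|e|$ and $|T^*|=|T|$, while $T^*$ has smaller defect than $T$. By the induction on the defect, there are $1$-bounded functions $b_t$ on $V_{e^*\setminus t}$, for $t\in T^*$, with $\int_{e^*}D\prod_{t\in T^*}b_t\gtrsim1$. By Lemma \ref{project} once more,
\begin{equation}\label{step2}
\int_{e^+}(fb_{s'})\,(f'b_s)\prod_{t\in T_0}(a_tb_t)\gtrsim1 .
\end{equation}

\emph{Step 3.} The function $b_{s'}$ depends on neither $x_{s'}$ nor $x_u$. Hence $g=fb_{s'}$ is a $1$-bounded function on $V_e$. The remaining factors in \eqref{step2} form a $(T\setminus u)$-cut function on $V_{e^+}$. By Proposition \ref{gvn} we have $\Box_{e,T\setminus u}(g)\gtrsim1$. By the induction on $|T|$, there is a $(T\setminus u)$-cut function $b$ on $V_e$ with $\int_efb_{s'}b\gtrsim1$. As $b_{s'}$ does not depend on $x_u$, the product $b_{s'}b$ is a $T$-cut function on $V_e$. Thus $\cut_{e,T}(f)\gtrsim1$.
\end{proof}

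\begin{remark}
Replacing $a_u$ by the dual function $D$ of the other factors is a familiar device; see for instance \cite{cfz} and \cite{pp}. Here it serves to move the problem to the blow-up $e^*$, which has more twins. The quantity $|e|+|T|$ never increases in the induction, and this is why blow-ups with $2n$ vertices suffice.
\end{remark}

\begin{corollary}\label{descent}
For every $\alpha>0$ there is $\beta=\beta(\alpha,n)>0$ with the following property. If $\eta\le\beta$, $\emptyset\ne e\subsetneq J$, and $f$ is a $1$-bounded function on $V_e$ with $\cut_{J,e}(f)\ge\alpha$, then $\cut_{e,e}(f)\ge\beta$.
\end{corollary}

\begin{proof}
We have $|J|+|e|\le2n-1$ and $2|e|\le2n-2$. Apply Propositions \ref{gvn} and \ref{inverse} with $T=e$.
\end{proof}

\section{A transference principle}\label{S7}

Corollary \ref{descent} says that a limit of pseudorandom weight systems is regular in the sense of Section \ref{S3}, just as a limit of unweighted systems is. We take the limit by means of an ultraproduct, as Elek and Szegedy \cite{es} do for dense hypergraphs and Towsner \cite{towsner} does for sparse ones.

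\begin{proof}[Proof of Theorem \ref{removal}]
Consider the non-negative measures $\lambda$ on $V_J$, supported on $X$, such that
\begin{equation}\label{packing}
\lambda\{x:x_e=z\}\le\mu_e(z)/|V_e|\qquad\text{for all }e\in\cH\text{ and }z\in V_e .
\end{equation}
They form a compact set, so we may choose one of largest total mass. Let $D_e$ be the set of $z\in V_e$ for which \eqref{packing} is an equality. Every $x\in X$ has $x_e\in D_e$ for some $e$, since otherwise we could add mass at $x$. Also $\int_e1_{D_e}\le\lambda(X)$. It therefore suffices to show that $\lambda(X)\le\epsilon$ when $\eta$ is small enough.

Suppose that this is false. Then there is a sequence of examples, indexed by $l$, with $\eta_l\to0$ and $\lambda_l(X_l)>\epsilon$. We may assume that $J$ and $\cH$ do not depend on $l$. Fix a non-principal ultrafilter, and let $\Omega$ be the ultraproduct of the sets $V_J^{(l)}$. Call an ultraproduct of subsets that depend only on $x_e$ an \emph{$e$-set}, and let $\cB_e$ be the $\sigma$-algebra generated by the $e$-sets.

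We use the standard properties of Loeb's construction (see \cite{es}). The ultralimits of the measures $\int_J$ and $\lambda_l$ extend to countably additive measures $\mu$ and $\lambda$ on $\cB_J$. The ultralimit of a sequence of $1$-bounded functions of $x_e$ is $\cB_e$-measurable, and its integral is the ultralimit of the integrals. Such ultralimits are dense, in $L^1(\mu)$, among the $1$-bounded $\cB_e$-measurable functions.

The measure $\mu$ is a probability measure. By \eqref{packing} and Lemma \ref{project}, for $e\in\cH$ we have $\lambda\le\mu$ on $e$-sets, and hence on $\cB_e$. Let $E_e$ be the $e$-set defined by the sets $A_e^{(l)}$. Then $\mu(\bigcap_eE_e)=0$ and $\lambda(\bigcap_eE_e)\ge\epsilon$. This contradicts Proposition \ref{infinitary}, once we know the following.

\begin{claim}
The family $(\cB_e)$ is regular.
\end{claim}

Let $e$, $f$ and $g_t$ be as in the definition of regularity, and suppose that the integral is not zero. After rescaling, we may assume that all the functions are $1$-bounded and that $\int f\prod_tg_t\,d\mu=2\alpha>0$. Let $\beta$ be given by Corollary \ref{descent}. Approximate $f$ and the $g_t$ by ultralimits $\tilde f$ and $\tilde g_t$ of $1$-bounded functions $f_l(x_e)$ and $g_{t,l}(x_{J\setminus t})$, so closely that
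\[
\|f-\tilde f\|_{L^1(\mu)}<\beta\qquad\text{and}\qquad\int\tilde f\prod_t\tilde g_t\,d\mu>\alpha .
\]
For all $l$ in a set belonging to the ultrafilter, we have $\cut_{J,e}(f_l)\ge\alpha$ and $\eta_l\le\beta$. For these $l$ there is an $e$-cut function $b_l$ on $V_e^{(l)}$ with $\int_ef_lb_l\ge\beta$. The ultralimit $b$ of the $b_l$ is $1$-bounded and $\cB_{e,|e|-1}$-measurable, and Lemma \ref{project} gives $\int\tilde fb\,d\mu\ge\beta$. Hence $\int fb\,d\mu>0$, contrary to $\E(f|\cB_{e,|e|-1})=0$. This proves the claim and the theorem.
\end{proof}

The passage from removal to constellations follows Solymosi \cite{solymosi}; see also \cite{gowers} and \cite{cmt}.

\begin{proof}[Proof of Theorem \ref{relative}]
We use the weight system \eqref{muI}. Let $\cH$ consist of the sets $J\setminus j$ with $1\le j\le k$, and let $A_{J\setminus j}$ be the set where $\psi_j\in A$. Then $X$ is the set of $y\in V_J$ with $x+rS\subset A$, in the notation of \eqref{param}. Let $\eta$ be given by Theorem \ref{removal} for $n=k+1$ and $\epsilon=\delta(2k)^{-k}$.

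The number of $(y_1,\dots,y_k)\in V^k$ with sum zero is at least $(2\lfloor M/k\rfloor+1)^{k-1}\ge(|V|/2k)^{k-1}$. For each such tuple and each $x\in A$, put $y_0=x+\sum_iy_iv_i\in U$. This gives a point $y\in X$ with $\psi_j(y)=x$ for all $j$. Such a point is determined by any one of its faces $y_{J\setminus j}$. By Lemma \ref{forms}(ii), each of these faces has weight $\mu_{J\setminus j}(y)=\prod_a\nu_a(F_a(x))$.

If $\int_J1_X\le\eta$, then each of these points has a face in one of the sets $D_e$ of Theorem \ref{removal}. Consequently
\[
k\epsilon\ge\sum_{e\in\cH}\int_e1_{D_e}\ge\frac{(|V|/2k)^{k-1}}{|U||V|^{k-1}}\sum_{x\in A}\prod_a\nu_a(F_a(x))\ge2k\epsilon,
\]
which is absurd. So $\int_J1_X>\eta$. The weight $\mu_J(y)$ equals $\prod_a\prod_{G\in\cG_a}\nu_a(G(x,r))$, and each pair $(x,r)$ comes from at most $|V|^{k-1}$ points $y$. Since $|V_J|=|U||V|^k$, the theorem follows.
\end{proof}

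\begin{proof}[Proof of Theorem \ref{product}]
Take $m=d$ and $F_a=x_a$, and let each $\nu_a$ be $\nu$, regarded as a periodic function on $\Z$. By Lemma \ref{forms}(i), each $\cG_I$ is a system of non-zero, pairwise non-proportional linear forms. Choose $L$ to bound the number of forms, the number of variables and the coefficients, for all $|I|\le2k+2$. This $L$ depends only on $S$.

Take $W=1$ and $M=(N-1)/2$, and identify $A$ with a subset of $[1,N]^d$. Let $U$ be a cube of side $CN$ containing $A+Vv_1+\dots+Vv_k$, where $C$ is an integer depending only on $S$. The coordinates of a random point of $V_I$ are independent and uniform modulo $N$. So the $(L,\eta)$-linear forms condition implies the $\eta$-polynomial forms condition on $(U,V)$.

Now apply Theorem \ref{relative} with $\delta/C^d$ in place of $\delta$. Each residue class of $(x,r)$ modulo $N$ contains at most $k$ of the pairs counted there. Indeed, there are at most $k$ choices for $r$, and then $x$ is determined by $x+rv_1\in[1,N]^d$. The theorem follows, with $\eta=\eta(k,\delta/C^d)/k$.
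\end{proof}

\begin{proof}[Proof of Corollary \ref{random}]
Let $L$ be as above, and put $c=1/(3L)$ and $\nu=p^{-1}1_P$. Fix forms $\ell_1,\dots,\ell_t$ as in the linear forms condition, and let $N$ be large. For all but a proportion $O(1/N)$ of the pairs $(y,y')$, the $2t$ values $\ell_i(y)$, $\ell_i(y')$ are distinct. Hence the random variable $\E_y\prod_i\nu(\ell_i(y))$ has first and second moments $1+O(p^{-2L}/N)=1+o(1)$.

By Chebyshev's inequality, for any fixed $\eta$ the $(L,\eta)$-linear forms condition holds with probability $1-o(1)$. In the same way, $|P|\ge pN/2$ with probability $1-o(1)$. Apply Theorem \ref{product} with $\delta/2^d$ in place of $\delta$. The terms with $r=0$ contribute at most $p^{-L}/N=o(1)$.
\end{proof}

\begin{remark}
Because of the ultraproduct, the proof gives no explicit dependence of $\eta$ on $\delta$. The complexity $L$ in Theorem \ref{product} and the exponent $c$ in Corollary \ref{random} are explicit.
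\end{remark}

\section{Elementary arithmetic modulo $p$}\label{S8}

We need two facts about zeros of polynomials modulo primes. The first is classical, and is used only in deducing Theorem \ref{primes} from Theorem \ref{sifted}.

\begin{lemma}\label{mertens}
For $z\ge3$ we have $\sum_{p\le z}\gamma_a(p)=\log\log z+O(1)$.
\end{lemma}

\begin{proof}
The absolutely irreducible factors of $F_a$ are distinct and conjugate over $\Q$. Let $K$ be the field of definition of one of them. For all but finitely many $p$, the number of absolutely irreducible factors of $F_a$ modulo $p$ that are defined over $\Fp$ equals the number $n_K(p)$ of prime ideals of $K$ of norm $p$. The Lang-Weil estimate \cite{lw} gives $\gamma_a(p)=n_K(p)/p+O(p^{-3/2})$. By the prime ideal theorem, $\sum_{p\le z}n_K(p)/p=\log\log z+O(1)$.
\end{proof}

\begin{lemma}\label{coprime}
Let $G,G'\in\Z[X,h]$ be irreducible over $\Q$ and non-proportional, where $X$ consists of $D\ge d$ variables and $h$ of $s\ge0$ variables. Suppose that $G=F_a(X'+\ell(h))$, where $X'$ consists of $d$ of the variables of $X$ and $\ell$ is an integral linear map. Then there is a non-zero $\Delta\in\Z[h]$ such that, for all $h\in\Z^s$ and all primes $p\nmid\Delta(h)$,
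\[
\#\{X\in\Fp^D:G(X,h)=G'(X,h)=0\}\ll_{G,G'}p^{D-2}.
\]
\end{lemma}

\begin{proof}
The leading form of $F_a$ is non-zero at some primitive vector. After a unimodular change of the variables $X'$, we may therefore assume that $G$ has positive degree in $X_1$, with a non-zero integer $c$ as its leading coefficient.

By Gauss's lemma, $G$ and $G'$ are coprime as polynomials in $X_1$ over the field of rational functions in the other variables. So the ideal that they generate in $\Z[X,h]$ contains a non-zero polynomial $G''$ not involving $X_1$. Regard $G''$ as a polynomial in $X_2,\dots,X_D$ over $\Z[h]$, and let $\Delta$ be $c$ times one of its non-zero coefficients.

If $p\nmid\Delta(h)$, then $G''(\cdot,h)$ is non-zero modulo $p$. It therefore has $O(p^{D-2})$ zeros in $\Fp^{D-1}$, and none if $D=1$. Each of these extends to at most $\deg F_a$ zeros of $G(\cdot,h)$.
\end{proof}

\section{A pseudorandom measure that majorizes a sifted set}\label{S9}

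In this section we construct the objects in Theorem \ref{majorant} and check (1)--(3). The smooth cutoff and its Fourier expansion are taken from \cite{tao-g} and \cite[Appendix D]{gt-linear}. We use the following data.
\begin{itemize}
\item $R=N^{1/(10t_0)}$, where $t_0$ is the largest length of a list $\cG_I$ with $|I|\le2k+2$. In particular $R$ does not depend on $\eta$.
\item $w$ is a large constant, to be chosen in terms of $\eta$, and $W=\prod_{p\le w}p$. Implied constants never depend on $w$, and $N$ is large in terms of $w$.
\item $\cP'_a=\cP_a\cap(w,R]$ and $\tau_a=\exp\big(-\sum_{p\in\cP'_a}\gamma_a(p)\big)\ge\Pi_a$.
\item $\chi:\R\to[0,1]$ is a fixed smooth function, supported on $[-1,1]$, with $\chi(0)=1$.
\item $\Lambda_a(z)=\sum_{q\mid z}(-1)^{\omega(q)}\chi(\log q/\log R)$ for $z\in\Z$. Here $q$ runs over products of distinct primes of $\cP'_a$, and $\omega(q)$ is the number of prime factors of $q$.
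\item $Z_a$ is the mean value of the periodic function $\Lambda_a(F_a(x))^2$ on $\Z^d$, and $\nu_a=\Lambda_a^2/Z_a$.
\end{itemize}

Write $\chi(u)=\int_\R\phi(\xi)e^{-i\xi u}\,d\xi$, where $\phi$ is rapidly decreasing. Put
\[
u_p(\xi,\xi')=(1-p^{-i\xi/\log R})(1-p^{-i\xi'/\log R}).
\]
The sum over $q$ factors, and we obtain
\begin{equation}\label{fourier}
\Lambda_a(z)^2=\iint\phi(\xi)\phi(\xi')\prod_{p\in\cP'_a,\ p\mid z}u_p(\xi,\xi')\,d\xi\,d\xi' .
\end{equation}
By the Chinese remainder theorem,
\begin{equation}\label{Za}
Z_a=\iint\phi(\xi)\phi(\xi')E_a(\xi,\xi')\,d\xi\,d\xi',\qquad E_a=\prod_{p\in\cP'_a}\big(1-(1-u_p)\gamma_a(p)\big).
\end{equation}

\begin{lemma}\label{euler}
We have $|E_a(\xi,\xi')|\le\tau_a(2+|\xi|)^C$ and $Z_a\asymp\tau_a$.
\end{lemma}

\begin{proof}
We have $|u_p|\le2\min(2,|\xi|\log p/\log R)$. Splitting the sum at $p=R^{1/(2+|\xi|)}$ and using Mertens' estimates, we find that $\sum_{p\le R}|u_p|/p\ll\log(2+|\xi|)$. The factor of $E_a$ at $p$ has modulus at most $\exp(-\gamma_a(p)+\gamma_a(p)|u_p|)$. This gives the first bound, and then $Z_a\ll\tau_a$ by \eqref{Za}.

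For the lower bound, note that $\Lambda_a(z)=1$ if no prime of $\cP'_a$ divides $z$. Hence $Z_a\ge\prod_{p\in\cP'_a}(1-\gamma_a(p))$. This is $\gg\tau_a$, because $\gamma_a(p)\le1/2$ for $p>w$ and $\sum_p\gamma_a(p)^2\ll1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{majorant}, apart from \textup{(4)}]
Lemma \ref{coprime} with $s=0$ shows that two of the $F_a$ vanish together on a proportion $O(p^{-2})$ of $\Fp^d$. (The finitely many exceptional primes are absorbed by the constant.) So for each $p$, the sifted points avoid a proportion at least $\sum_{a:\,p\in\cP_a}\gamma_a(p)-O(p^{-2})$ of the residue classes modulo $p$. The number of classes modulo $W$ that meet $A$ is therefore
\[
\ll W^d\exp\Big(-\sum_a\sum_{p\in\cP_a,\ p\le w}\gamma_a(p)\Big).
\]
Since $\sum_{R<p\le N}1/p\ll1$, there is $b\in\Z^d$ such that $A'=A\cap(b+W\Z^d)$ satisfies
\begin{equation}\label{class}
|A'|\gg\delta(N/W)^d\prod_a\tau_a .
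\end{equation}

Let $Q^+$ be a cube of side $O(N)$ containing $Q+Vv_1+\dots+Vv_k$, and put $U=Q^+\cap(b+W\Z^d)$. Then $U$ is a product of $d$ progressions with difference $W$, each having $\asymp N/W$ terms. As $V\subset W\Z$, property (1) holds. Property (2) holds because $\Lambda_a(F_a(x))=1$ for sifted $x$. Property (3) and the bound $Z_a\gg\Pi_a$ follow from \eqref{class} and Lemma \ref{euler}.
\end{proof}

\section{The polynomial forms condition}\label{S10}

It remains to prove property (4). Here $o(1)$ denotes a quantity that tends to $0$ as $N\to\infty$ with $w$ fixed, uniformly in $Q$, $b$, $H$ and the $\cP_a$.

\begin{proposition}\label{pfc}
Let $L$ be large enough in terms of the $F_a$ and $S$. Then for every blow-up $I$ with $|I|\le2k+2$,
\[
\E_{y\in V_I}\prod_{G\in\cG_I}\nu_{a(G)}(G(y))=1+O(1/w)+o(1).
\]
\end{proposition}

\begin{proof}
Let $\cG_I$ consist of $G_1,\dots,G_t$, with types $a_1,\dots,a_t$. We may assume that $t\ge1$. Write $y=(X,h)$, where $X\in\Z^D$ collects the copies of $y_0$, each of which ranges over $U$, and $h\in V^s$ collects the other variables. By Lemma \ref{forms}(i), Lemma \ref{coprime} applies to each pair $G_i,G_j$ with $i\ne j$. Let $\Delta\in\Z[h]$ be the product of the resulting polynomials.

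We first fix $h$ and average over $X$. The product $\prod_i\Lambda_{a_i}(G_i(X,h))^2$ is a sum of at most $R^{2t}$ terms. Each term is a $1$-bounded function of $X$ that is periodic modulo an integer $q\le R^{2t}$ coprime to $W$. The distribution of $X$ modulo such a $q$ is within $O(qW/N)$ of uniform in total variation. So the average over $X$ differs by $O(WR^{4t}/N)=O(WN^{-1/2})$ from the mean value $\mathcal M(h)$ of the same product over all $X\in\Z^D$.

By \eqref{fourier} and the Chinese remainder theorem,
\[
\mathcal M(h)=\int_{\R^{2t}}\prod_{w<p\le R}e_p\ \prod_{i=1}^t\phi(\xi_i)\phi(\xi'_i)\,d\xi_i\,d\xi'_i,
\]
where
\[
e_p=\E_{X\in\Fp^D}\prod_{i:\,p\in\cP'_{a_i}}\Big(1-\big(1-u_p(\xi_i,\xi'_i)\big)1_{p\mid G_i(X,h)}\Big).
\]
We compare this with
\[
e'_p=\prod_{i:\,p\in\cP'_{a_i}}\Big(1-\big(1-u_p(\xi_i,\xi'_i)\big)\gamma_{a_i}(p)\Big),\qquad\text{for which}\quad\prod_{w<p\le R}e'_p=\prod_{i=1}^tE_{a_i}(\xi_i,\xi'_i).
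\]
The polynomial $G_i(\cdot,h)$ is a translate of $F_{a_i}$ in $d$ of the variables, so the event $p\mid G_i(X,h)$ has probability exactly $\gamma_{a_i}(p)$. Thus $e_p$ and $e'_p$ are both $1+O(1/p)$, and their expansions have the same terms of first order. If $p\nmid\Delta(h)$, then any two of these events occur together with probability $O(p^{-2})$, and so $e_p-e'_p=O(p^{-2})$. As $|e'_p|\ge1/2$ for $p>w$, we conclude that
\[
\Big|\prod_pe_p-\prod_pe'_p\Big|\le(K(h)-1)\prod_p|e'_p|,\qquad K(h)=\prod_{p>w}\Big(1+\frac C{p^2}\Big)\prod_{\substack{w<p\le R\\ p\mid\Delta(h)}}\Big(1+\frac Cp\Big).
\]
Integrating, and using \eqref{Za} and Lemma \ref{euler}, we obtain
\[
\mathcal M(h)=\big(1+O(K(h)-1)\big)\prod_iZ_{a_i}.
\]
Since $Z_a\gg(\log N)^{-C}$, the error $O(WN^{-1/2})$ is still $o(1)$ after division by $\prod_iZ_{a_i}$. As $K\ge1$, the proposition reduces to the following estimate.

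\begin{claim}
$\E_{h\in V^s}K(h)\le1+O(1/w)+o(1)$.
\end{claim}

Recall that $|V|=2M+1$ and $M\gg\log^LN/W$. The proportion of $h$ with $\Delta(h)=0$ is $O(1/M)$, and we always have $K(h)\ll(\log N)^C$. These $h$ therefore contribute $o(1)$, provided that $L>C$.

For the other $h$ we have $1\le|\Delta(h)|\le M^{O(1)}$. Put $z=\frac1{10}\log M$. Then $\Delta(h)$ has $O(\log M/\log\log M)$ prime factors larger than $z$, and together they contribute a factor $1+o(1)$ to $K(h)$. The product $q$ of the primes in $(w,z]$ is at most $M^{1/2}$ and is coprime to $W$. So each residue class of $h$ modulo $q$ has probability $(1+o(1))q^{-s}$. Modulo a prime $p$, the polynomial $\Delta$ vanishes on a proportion $O(1/p)$ of the classes. Hence the $h$ with $\Delta(h)\ne0$ contribute at most
\[
(1+o(1))\prod_{p>w}\big(1+O(p^{-2})\big)=1+O(1/w)+o(1).
\]
This proves the claim and the proposition.
\end{proof}

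\begin{proof}[Proof of property \textup{(4)} in Theorem \ref{majorant}]
Up to isomorphism there are finitely many blow-ups with $|I|\le2k+2$. Choose $w$ so that the term $O(1/w)$ in Proposition \ref{pfc} is at most $\eta/2$ for all of them. Then choose $N_0$ so that the term $o(1)$ is at most $\eta/2$ for $N\ge N_0$.
\end{proof}

\end{document}
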